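\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\out}{out}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}

\title{An undecidability theorem for closed connected sets of valuation rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $D$ be a regular local ring, and let $\Val(D)$ be the space of valuation overrings that dominate $D$. If $D$ has dimension two, then every closed connected subset of $\Val(D)$ has the form $\Val(R)$ for an integrally closed local ring $R$. We prove that in every sufficiently large dimension, and over every ground field, no algorithm recognizes the closed connected sets of this form. This is so even for the set of valuation rings centered on a curve. Consequently, it is undecidable whether a complete connected curve in a nonsingular rational variety is algebraically contractible.
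\end{abstract}

\section{Introduction}

By Zariski's Connectedness Theorem, the closed fibers of a projective birational morphism onto a normal variety are closed and connected. The converse problem is to say which closed connected sets occur as fibers. On surfaces this is the subject of the contraction criteria of Castelnuovo, Grauert \cite{Grauert} and Artin \cite{Artin62}. In higher dimension Artin \cite{Artin70} gave a criterion for contraction to an algebraic space, but that space need not be a variety \cite[Appendix~B]{Hartshorne}. We show that the converse problem for varieties and their local rings has no algorithmic solution.

Heinzer, Loper, Olberding and Toeniskoetter put this problem in a form that does not depend on a model. Let $D$ be a local domain with quotient field $F$, and let $\Val(D)$ be the space of valuation rings of $F$ that dominate $D$. They prove in \cite{HLOT1} that an integrally closed local overring $R$ that dominates $D$ and is residually algebraic over $D$ gives a closed connected subset $\Val(R)$ of $\Val(D)$. In the other direction, the intersection $A(Z)$ of the rings in a closed connected subset $Z$ is such a local ring. We call $Z$ a {\it fiber} if $Z=\Val(R)$ for an integrally closed local overring $R$ of $D$. In this case $R=A(Z)$, so the two constructions are inverse to each other exactly on the fibers.

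If $D$ is a two-dimensional regular local ring, then every closed connected set is a fiber \cite[Theorem~1.2]{HLOT2}. This is the basis of a program for classifying the integrally closed overrings of $D$; see \cite{HLOT3}. An extension of that program to higher dimension would begin with a description of the fibers, at least among the sets given by finitely many data. We call a subset of $\Val(D)$ {\it constructible} if it is a finite union of sets of the form
$$\{V\in\Val(D): a_1,\ldots,a_s\in V,\ b_1,\ldots,b_t\in{\mathfrak m}_V\},$$
and we call the lists of elements $a_i,b_j\in F$ a {\it description} of the set.

\begin{theorem}[Undecidability of fibers]\label{main}
There is an integer $n_0$ with the following property. Let $k$ be a field, let $n\geq n_0$, and let $D=k[x_1,\ldots,x_n]_{(x_1,\ldots,x_n)}$. No algorithm decides, from a description over the prime field of a closed connected constructible subset $Z$ of $\Val(D)$, whether $Z$ is a fiber.

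This remains true if we admit only sets $Z$ such that $A(Z)$ is essentially of finite type over $k$ and $Z$ consists of the valuation rings centered on a complete connected curve in a nonsingular variety with function field $F$.
\end{theorem}

Thus no computable condition on dual complexes, intersection numbers or infinitesimal neighborhoods characterizes the fibers. This includes the case of a finite ground field, where Artin's criterion for surfaces is purely numerical. The integer $n_0$ given by the proof is large. We do not determine its least value, and in particular the argument does not settle dimension three.

In Section~2 we translate the question into one about rational functions. In Section~3 we construct rational varieties whose effective divisors are governed by a reflection group, and in Section~4 we make such a group simulate a universal computation. The theorem is proved in Section~5.

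Several of the tools have earlier sources. The reflections of Section~3 are the moves of Mozes' numbers game \cite{Mozes}. Their realization by birational involutions is a variant of constructions of Cantat and Oguiso \cite{CO} and Y\'a\~nez \cite{Yanez} for Calabi-Yau varieties. Graphs of monotone maps on a quadric of signature $(2,2)$ come from the work of Mess \cite{Mess}, and right-angled reflection groups in indefinite signature are studied in \cite{DGK}. The idea of encoding a computation in the intersection of a line with a Cantor set is due to Dube \cite{Dube}. Section~5 adapts Jouanolou's affine bundles \cite{Jouanolou} and Hironaka's use of a quotient by an involution \cite[Appendix~B]{Hartshorne}.

\begin{notation}
The following conventions are in force.
\begin{enumerate}
\item The maximal ideal of a local ring $R$ is written ${\mathfrak m}_R$.
\item Spaces of valuation rings carry the Zariski topology, and connected sets are nonempty.
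\item Varieties are integral and quasi-projective over $k$. Those constructed below are obtained by base change from the prime field.
\item A line bundle {\it isolates} a point $o$ if it has sections $s_0,\ldots,s_r$ such that $s_0(o)\ne0$ and $o$ is an isolated common zero of $s_1,\ldots,s_r$.
\end{enumerate}
\end{notation}

\section{Fibers in the Zariski-Riemann space}

In this section we relate fibers to rational functions on a model. Throughout the section, $D$ is a local domain essentially of finite type over $k$ with quotient field $F$. We use Krull's theorem that an integrally closed local domain $R$ equals $A(\Val(R))$, along with the following results.

\begin{theorem}\label{HLOT}
{\em \cite[Section~3]{HLOT1}} Let $R$ be a local overring of $D$ that dominates $D$. Then $\Val(R)$ is closed in $\Val(D)$ if and only if $R$ is residually algebraic over $D$. If $R$ is integrally closed, then $\Val(R)$ is connected.
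\end{theorem}

\begin{lemma}\label{components}
Let $f_1,\ldots,f_r\in F$. Each connected component of
$$Z^+=\{V\in\Val(D): f_1,\ldots,f_r\in{\mathfrak m}_V\}$$
is of the form $\Val(R)$ for a normal local ring $R$ essentially of finite type over $D$.
\end{lemma}

\begin{proof}
If $Z^+$ is nonempty, then ${\mathfrak m}_D$ and the $f_i$ generate a maximal ideal ${\mathfrak n}$ of $D'=D[f_1,\ldots,f_r]$, and $Z^+=\Val(D'_{\mathfrak n})$. The integral closure of $D'_{\mathfrak n}$ is a finite extension. Let $R_1,\ldots,R_t$ be its localizations at maximal ideals. Then $Z^+$ is the disjoint union of the sets $\Val(R_j)$, which are closed and connected by Theorem~\ref{HLOT}.
\end{proof}

The lemma gives an elementary restatement of the problem in Theorem~\ref{main}.

\begin{proposition}
A closed connected constructible subset $Z$ of $\Val(D)$ is a fiber if and only if $Z=\{V\in\Val(D):f_1,\ldots,f_r\in{\mathfrak m}_V\}$ for some $f_1,\ldots,f_r\in F$.
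\end{proposition}

\begin{proof}
One direction is Lemma~\ref{components}. Suppose $Z=\Val(R)$. By Theorem~\ref{HLOT}, $R$ is integral over $D+{\mathfrak m}_R$, so $Z=\{V\in\Val(D):{\mathfrak m}_R\subseteq{\mathfrak m}_V\}$. The complement of $Z$ is compact in the patch topology, and it is covered by the patch open sets $\{V:f\notin{\mathfrak m}_V\}$, where $f\in{\mathfrak m}_R$. Finitely many of these suffice.
\end{proof}

The sets that we construct arise as in the next lemma.

\begin{lemma}\label{geometric}
Let $W\to\Spec B$ be a projective birational morphism of normal varieties with function field $F$. Let $E$ be the fiber over a closed point whose local ring $R_0$ dominates $D$. Let $Y$ be a closed connected proper subset of $E$, and let $Z$ be the set of valuation rings centered on $Y$. Then $Z$ is a closed connected constructible subset of $\Val(D)$.
\begin{enumerate}
\item[$(1)$] If every element of $F$ that is regular along $Y$ is regular along $E$, then $A(Z)=R_0$ and $Z$ is not a fiber.
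\item[$(2)$] Suppose $f_1,\ldots,f_r\in F$ are regular along $Y$, and $Y$ is their set of common zeros in a neighborhood of $Y$ in $E$. Then $Z$ is a fiber and $A(Z)$ is essentially of finite type over $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
The center map $\Val(R_0)\to E$ is surjective, continuous and closed \cite[Lemma~4, p.~117]{ZS}. By Theorem~\ref{HLOT} its fibers are connected and $\Val(R_0)$ is closed in $\Val(D)$. Hence $Z$ is closed and connected. Affine charts of $W$ and equations for $Y$ give a description of $Z$. Since $W$ is normal, $A(Z)$ is the ring of functions regular along $Y$.

In (1), it follows that $A(Z)=A(\Val(R_0))=R_0$, and $\Val(R_0)\neq Z$ because $Y\ne E$. In (2), the set $Z$ is open and closed in $\{V\in\Val(R_0):f_1,\ldots,f_r\in{\mathfrak m}_V\}$, so Lemma~\ref{components} applies with $R_0$ in place of $D$.
\end{proof}

\section{Reflections and line bundles}

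We now construct varieties on which the existence of sections is a combinatorial question. By a {\it complete graph} we mean a finite graph without loops, on a set $I$ of at least three vertices, in which distinct vertices $i,j$ are joined by $m_{ij}\geq1$ edges. Let $n_i\geq2$ be the number of edges at $i$. To {\it fire} $i$ is to apply the involution $r_i$ of ${\mathbb R}^I$ given by
$$(r_id)_i=-d_i,\qquad (r_id)_j=d_j+2m_{ij}d_i\quad(j\ne i).$$
Writing $|d|=\sum_j d_j$, we have $|r_id|=|d|+(2n_i-2)d_i$. We say $d$ is {\it eventually nonnegative} (respectively, {\it eventually positive}) if some sequence of firings makes all its entries nonnegative (respectively, positive).

\begin{lemma}\label{pingpong}
Start from a vector with nonnegative entries and fire a sequence of vertices, never the same vertex twice in succession. Then at each step the entry at the vertex being fired is nonnegative.
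\end{lemma}

\begin{proof}
We show by induction that the vector $d$ obtained just after firing $i$ satisfies $d_l\geq-d_i\geq0$ for all $l\ne i$. This is clear after the first step. Suppose it holds and $j\neq i$ is fired next. Then $d_j\geq0$ and $d_l+d_j\geq0$ for all $l\ne j$. Hence $(r_jd)_l\geq d_l+2d_j\geq d_j=-(r_jd)_j$.
\end{proof}

For the triangle, firing is Selling's reduction of binary quadratic forms. If $Q\in{\mathbb R}[x]$ has degree at most two, define $\delta(Q)\in{\mathbb R}^3$ by
$$Q=\delta_1x^2+\delta_2(1-x)^2+\delta_3.$$

\begin{lemma}\label{triangle}
Regard $\delta(Q)$ as a vector on the triangle. If $\delta(Q)$ is eventually nonnegative, then $Q\geq0$ on ${\mathbb R}$. The $Q$ for which $\delta(Q)$ is eventually positive form an open set that is dense in the cone of all $Q\geq0$.
\end{lemma}

\begin{proof}
View $Q$ as a binary form. Suppose $Q=\sum d_i\ell_i^2$, where the $\ell_i$ are pairwise independent linear forms with sum zero. Since $\ell_1^2+(\ell_3-\ell_2)^2=2\ell_2^2+2\ell_3^2$, the vector $r_1d$ expresses $Q$ in terms of the triple $(\ell_3-\ell_2,\ell_2,-\ell_3)$, and similarly for $r_2$ and $r_3$. This proves the first assertion.

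If $Q$ is positive definite, then evaluation at the zeros of the $\ell_i$ shows that $d_i+d_j>0$ for $i\neq j$, so $|d|>0$. If also $d$ is integral, then repeatedly firing negative entries must terminate, because each such firing lowers $|d|$. Adding a small positive multiple of $\sum\ell_i^2$ for the final triple makes all entries positive. Density follows, since the rational positive definite forms are dense in the cone. Openness is clear.
\end{proof}

\begin{proposition}\label{variety}
For each complete graph $\Gamma$ there are an iterated projective bundle $X_\Gamma$ over $k$, a rational point $o$ of $X_\Gamma$, and an explicit homomorphism $d\mapsto L(d)$ from ${\mathbb Z}^I$ to $\Pic X_\Gamma$ with the following properties.
\begin{enumerate}
\item[$(1)$] If $L(d)$ has a nonzero section, then $d$ is eventually nonnegative.
\item[$(2)$] If $d$ is eventually positive, then $L(d)$ isolates $o$.
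\end{enumerate}
\end{proposition}

\begin{proof}
Let $H_i=k^{n_i+2}$, with coordinates indexed by $0,\ldots,n_i+1$. Consider tuples consisting of a vector $v_i\in H_i$ and a quadratic form $q_i$ on $H_i$ for each vertex $i$, and a bilinear form $B_e$ on $H_i\times H_j$ for each edge $e$ joining $i$ and $j$. All of these are nonzero and taken up to scalars. Let $X_\Gamma$ be the subvariety of this product of projective spaces defined by
$$q_i(v_i)=0,\qquad B_e(v_i,v_j)=0.$$
It is a fiber product of projective bundles over $\prod_i{\mathbb P}(H_i)$.

Let $h_i$ be the hyperplane class of $v_i$. For a vertex or edge $s$, let $\zeta_s$ be the hyperplane class of $q_s$ or $B_s$. Set
$$L(d,c)=\sum_i d_ih_i+\sum_s c_s\zeta_s,$$
and let $L(d)$ be the case in which $c_s=|d|$ for all $s$. If $L(d,c)$ has a nonzero section, then restriction to a general fiber over $\prod_i{\mathbb P}(H_i)$ shows that all $c_s\geq0$.

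Let $U_i$ be the open set on which the $n_i$ linear forms $B_e(\cdot,v_j)$ on $H_i$ are independent and $q_i$ is not identically zero on their common kernel $N$. Thus $N$ is a plane containing $v_i$. The complement of $U_i$ has codimension at least two. Indeed, for fixed vectors $v_j$ the linear forms range independently over a space of dimension $n_i+1$, and for fixed $N$ the form $q_i|_N$ ranges over a space of dimension two.

On $U_i$ the planes $N$ form a vector bundle ${\mathcal N}$, and $\det{\mathcal N}^\vee$ has class $\beta=\sum_e(h_j+\zeta_e)$, where $e$ runs over the edges at $i$ and $j$ is the other end of $e$. Dividing $q_i|_N$ by the linear form that vanishes on $v_i$ gives a surjection
$${\mathcal N}\longrightarrow({\mathcal N}/{\mathcal O}(-h_i))^\vee\otimes{\mathcal O}(\zeta_i).$$
Its kernel is the second zero of $q_i|_N$. Replacing $v_i$ by this zero defines an involution $\sigma_i$ of $U_i$. Taking determinants, we obtain $\sigma_i^*h_i=-h_i+2\beta+\zeta_i$, and $\sigma_i^*$ fixes the other classes $h_j$ and $\zeta_s$. Therefore $\sigma_i$ identifies the global sections of $L(d,c)$ with those of $L(r_id,c')$, where
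$$c'_i=c_i+d_i,\qquad c'_e=c_e+2d_i\ \text{ for edges $e$ at $i$},\qquad c'_s=c_s\ \text{ otherwise}.$$

To prove (1), fire negative entries for as long as possible. Each firing lowers $\sum_s c_s$, which remains a nonnegative integer, so the process terminates.

For (2), number the edges at $i$ by $e\mapsto\nu_i(e)\in\{2,\ldots,n_i+1\}$. Let $o$ be the point given by
$$v_i=(1,0,\ldots,0),\qquad q_i(x)=x_1^2,\qquad B_e(x,y)=x_{\nu_i(e)}y_0+x_0y_{\nu_j(e)}.$$
Then $o\in U_i$ and $\sigma_i(o)=o$ for every $i$. Suppose $d$ is obtained from a vector $d^0$ with positive entries by firings. We may assume that consecutive vertices are distinct. The bundle $L(d^0)$ is very ample, so it isolates $o$. Hence so does its transform $L(d,c)$ under the corresponding involutions. By Lemma~\ref{pingpong} and the inequality $2n_i-2\geq2$, each firing increases $|d|$ at least as much as it increases any $c_s$. Thus $c_s\leq|d|$ for all $s$, and $L(d)$ is the tensor product of $L(d,c)$ with a globally generated bundle. Therefore $L(d)$ isolates $o$.
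\end{proof}

\section{Tag systems and reflection groups}

In this section we encode a universal computation in a reflection group acting on ${\mathbb R}^4$. The limit set of the group lies on a decreasing curve in the plane, and it meets the diagonal exactly when the computation does not halt.

A {\it tag system} consists of a finite alphabet ${\mathcal A}$, a letter $\mathsf h\in{\mathcal A}$, and a word $P(a)$ of length at least two for each $a\in{\mathcal A}$. A nonempty word $w$ determines a unique infinite word $a_1a_2\cdots$ satisfying
$$a_1a_2a_3\cdots=w\,P(a_1)P(a_3)P(a_5)\cdots.$$
We say $w$ {\it halts} if $a_i=\mathsf h$ for some odd $i$.

\begin{lemma}\label{tag}
There is a tag system for which no algorithm decides whether a word halts.
\end{lemma}

\begin{proof}
Cocke and Minsky \cite{CM} simulate any Turing machine by a process that reads the first letter $a$ of a word, deletes the first two letters, and appends a word $P(a)$. The process continues as long as the machine does, and it reads a designated letter $\mathsf h$ exactly when the machine enters its halting state. Apply this to a universal machine. To obtain words of length at least two, adjoin a letter $\#$ with $P(\#)=\#\#$ and append $\#\#$ to every other $P(a)$. This only inserts pairs $\#\#$, so it does not change which of the original letters are read.
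\end{proof}

Fix such a tag system. Our first step is to realize its letters as M\"obius transformations. Let
$$S=\begin{pmatrix}3&4\\2&3\end{pmatrix},\qquad T=\begin{pmatrix}1&6\\0&1\end{pmatrix}.$$
On ${\mathbb R}\cup\{\infty\}$, the map $S$ sends the complement of $(-2,-1)$ onto $[1,2]$, and $S^{-1}$ sends the complement of $(1,2)$ onto $[-2,-1]$. Adjoin five letters $\mathsf c,\mathsf d,\mathsf e,\mathsf f,\mathsf t$ to ${\mathcal A}$, and list all the letters as $b_0,\ldots,b_m$, with $b_0=\mathsf c$ and $b_m=\mathsf d$. Identify $b_\ell$ with the matrix $T^\ell S^2T^{-\ell}$, and put
$$I_\ell=T^\ell[-2,2],\qquad I(b_\ell)=T^\ell[1,2],\qquad I(b_\ell^{-1})=T^\ell[-2,-1].$$
Then $b_\ell^{\pm1}$ maps the complement of $I(b_\ell^{\mp1})$ into $I(b_\ell^{\pm1})$ with derivative at most $1/25$. Hence the letters freely generate a group $\Phi$. For a reduced word $g=g_1\cdots g_t$, let $I(g)=g_1\cdots g_{t-1}I(g_t)$.

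The intervals attached to the prefixes of an infinite reduced word shrink to a point, which we call the {\it value} of the word. This value is irrational. Otherwise, for every $t$ it would be the image of a rational number under an element of $SL_2({\mathbb Z})$ with derivative at most $25^{-t}$ there, and its denominator would be at least $5^t$.

Next we define a finite automaton. Let $\Phi$ act on the right on four states $0,1,\bar0,\bar1$. The letter $\mathsf f$ interchanges $0$ and $1$, the letter $\mathsf e$ interchanges $0$ with $\bar0$ and $1$ with $\bar1$, and the other letters act trivially. Put $\rho_0=1$, $\rho_1=\mathsf f$, $\rho_{\bar0}=\mathsf e$ and $\rho_{\bar1}=\mathsf{fe}$. By Schreier's theorem, the stabilizer $\Phi_0$ of $0$ is free on the nontrivial elements $\rho_qb\rho_{qb}^{-1}$. These are
$$\mathsf f^2,\qquad\mathsf e^2,\qquad\mathsf f\mathsf e^2\mathsf f^{-1},\qquad\rho_qb\rho_q^{-1}\ \text{ for each letter $b$ that fixes $q$}.$$
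Each has the form $\rho b_\ell^\kappa\rho^{-1}$, where $\kappa\in\{1,2\}$ and $\rho$ does not end in $b_\ell$. We attach to it the matrix $g=\rho T^\ell$ and the interval $J=g[-2,S^{2\kappa-2}(2)]$.

These intervals are pairwise disjoint, because the $I_\ell$ are disjoint and $b_\ell$ maps the complement of $I_\ell$ into $I_\ell\setminus T^\ell[-2,S^2(2)]$. Number the generators $\gamma_1,\ldots,\gamma_M$, with attached data $\kappa_j,g_j,J_j$, so that $J_1<\cdots<J_M$. Thus $\gamma_j=g_jS^{2\kappa_j}g_j^{-1}$, $J_1=I_0$ and $J_M=I_m$.

For a word $v$ in ${\mathcal A}$, let $\widetilde v$ be the result of replacing each letter $a$ by $a\mathsf{tf}$. Define a word $\pi_j$ and a letter $\mu_j$ by
$$(\pi_j,\mu_j)=\begin{cases}(\mathsf c^j\mathsf d\,\widetilde{P(a)},\ \mathsf e)&\text{if }\gamma_j=a\in{\mathcal A},\\(\mathsf c^j\mathsf d,\ \mathsf e)&\text{if }\gamma_j=\mathsf t,\\(\mathsf c^j\mathsf d,\ \mathsf c)&\text{otherwise.}\end{cases}$$
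Let $\varphi:\Phi_0\to\Phi$ be the homomorphism with $\varphi(\gamma_j)=\pi_j\mu_j^{-\kappa_j}\pi_j^{-1}$.

The automaton starts in state $0$ and reads words that need not be reduced. On reading $b$ in state $q$, it moves to $qb$. It writes the word $\pi_j\mu_j^{-\kappa_j}\pi_j^{-1}$ if $\rho_qb\rho_{qb}^{-1}=\gamma_j$, and it writes nothing if $\rho_qb\rho_{qb}^{-1}=1$. On reading $b^{-1}$ in state $qb$, it moves to $q$ and writes the inverse word. Let $\out(g)$ be the word written while reading $g$. If $g$ ends in state $0$, then $\out(g)$ represents $\varphi(g)$.

Now fix a nonempty word $w$ in ${\mathcal A}$, and let $u=\widetilde w$. Put $\omega_0=u$ and $\omega_{t+1}=u\out(\omega_t)$. Each $\omega_t$ is a prefix of the next, and their limit $\omega$ satisfies $\omega=u\out(\omega)$. The {\it skeleton} of a word is obtained by erasing $\mathsf c^{\pm1}$ and $\mathsf d^{\pm1}$ and ignoring the signs of the remaining exponents.

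\begin{lemma}\label{skeleton}
The skeleton of $\omega$ is infinite and has no two consecutive letters equal. While reading $\omega$, the automaton reads $\mathsf t^{\pm1}$ in state $0$ infinitely often, and it reads $\mathsf h^{\pm1}$ in state $0$ if and only if $w$ halts.
\end{lemma}

\begin{proof}
The state and the skeleton of the output depend only on the skeleton of the input. Let
$$O(a)=\widetilde{P(a)}\ \mathsf e\ \widetilde{P(a)}^{\,\mathrm{rev}}\,\mathsf e,$$
where rev denotes reversal. A block $a\mathsf{tf}$ read from state $0$ leads to state $1$ and produces the skeleton $O(a)$. Read from state $1$, it leads to state $0$ and produces the empty skeleton. A block $\mathsf e\,\widetilde{P(a)}^{\,\mathrm{rev}}\mathsf e$ read from $q\in\{0,1\}$ passes through $\bar q$, returns to $q$, and produces the empty skeleton. By induction, the skeleton of $\omega$ is $\widetilde w\,O(a_1)O(a_3)O(a_5)\cdots$, and the letters of ${\mathcal A}$ read in state $0$ are $a_1,a_3,a_5,\ldots$. The assertions follow.
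\end{proof}

It follows that only $\mathsf c$ and $\mathsf d$ can cancel when $\omega$ is reduced. Thus $\omega$ reduces to an infinite word, whose value we denote by $z$.

We now pass to reflections. Let ${\mathbb V}={\mathbb R}^2\otimes{\mathbb R}^2$ and $\xi(x,y)=(x,1)\otimes(y,1)$. The group $SL_2\times SL_2$ preserves the symmetric bilinear form on ${\mathbb V}$ determined by
$$\langle\xi(x,y),\xi(x',y')\rangle=-(x-x')(y-y').$$
If $\langle\alpha,\alpha\rangle=-2$, write $s_\alpha(v)=v+\langle v,\alpha\rangle\alpha$. For a compact rectangle ${\mathcal R}\subset{\mathbb R}^2$, let ${\mathcal C}({\mathcal R})$ be the set of nonempty positive linear combinations of the $\xi(x,y)$ with $(x,y)\in{\mathcal R}$. We use two observations.
\begin{enumerate}
\item[(a)] If ${\mathcal R}$ lies strictly above and to the left of ${\mathcal R}'$, then the form is positive on ${\mathcal C}({\mathcal R})\times{\mathcal C}({\mathcal R}')$.
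\item[(b)] If $g$ and $h$ have no poles on $J$ and $J'$ respectively, then they are increasing there, and $(g,h)\,{\mathcal C}(J\times J')=\pm\,{\mathcal C}(gJ\times hJ')$.
\end{enumerate}
Let $J_j'=I(u\mathsf c^j\mathsf d)$. The map $\mathsf c$ is increasing on $[1,\infty)$ and sends it into $[1,2]$, and $u$ is increasing on $[1,2]$. Hence $J_1'>\cdots>J_M'$, and (a) applies to any two of the rectangles $J_j\times J_j'$.

\begin{lemma}\label{roots}
There are integral vectors $\alpha_j^+,\alpha_j^-\in{\mathcal C}(J_j\times J_j')$ of square $-2$, computable from $w$, such that
$$s_{\alpha_j^+}s_{\alpha_j^-}=(\gamma_j,\ u\varphi(\gamma_j)u^{-1}).$$
The product of any two distinct vectors among these is a positive even integer that does not depend on $w$.
\end{lemma}

\begin{proof}
The vectors $\alpha^+=\xi(1,-2)+\xi(2,-1)$ and $\alpha^-=\xi(-2,1)+\xi(-1,2)$ have square $-2$. We claim that
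$$s_{\alpha^\pm}(v\otimes v')=S^{\pm1}v'\otimes S^{\mp1}v.$$
For $\alpha^+$, both sides fix $\xi(1,-1)$ and $\xi(2,-2)$, and both interchange $\xi(1,-2)$ with $-\xi(2,-1)$. The case of $\alpha^-$ is symmetric. It follows that the product of the reflections in $(S^{2\kappa-2},1)\alpha^+$ and $\alpha^-$ is $(S^{2\kappa},S^{-2\kappa})$.

Write $\mu_j=b_\ell$ and $h_j=u\pi_jT^\ell$. Since $\pi_j$ does not end in $\mu_j$, we have $h_j[-2,2]\subseteq J_j'$. Put
$$\alpha_j^+=\pm(g_jS^{2\kappa_j-2},h_j)\alpha^+,\qquad\alpha_j^-=\pm(g_j,h_j)\alpha^-,$$
with the signs chosen by (b) so that these lie in ${\mathcal C}(J_j\times J_j')$. Conjugation by $(g_j,h_j)$ gives the formula in the lemma.

The product $\langle\alpha_j^-,\alpha_j^+\rangle$ is positive by (a), applied to $g_j[-2,-1]\times h_j[1,2]$ and $g_j[1,2]\times h_j[-2,-1]$. Products for different indices are positive by (a) as well. They are all even, since $S$ and $T$ are congruent to the identity and $\alpha^+\equiv\alpha^-$ modulo $2$. Finally, a change of $u$ moves all the vectors by one isometry, up to signs, so it does not change these positive products.
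\end{proof}

Let $\Delta^*$ be the set of all the $\alpha_j^\pm$, and let $\Delta$ be obtained by omitting the two for which $\gamma_j=\mathsf h$. For $\Theta=\Delta$ or $\Delta^*$, the numbers $\frac12\langle\alpha,\beta\rangle$ define a complete graph on $\Theta$. Let $G_\Theta$ be the group generated by the reflections in the elements of $\Theta$.

We identify a linear functional $\lambda$ on ${\mathbb V}$ with the function $\lambda(x,y)=\lambda(\xi(x,y))$, which is a combination of $1,x,y,xy$. Firing $\alpha$ in the vector $(\lambda(\beta))_{\beta\in\Theta}$ amounts to replacing $\lambda$ by $\lambda\circ s_\alpha$.

Let $v_j=\alpha_j^++\alpha_j^-$. Let $K_\Theta$ be the closed convex cone spanned by the $G_\Theta$-orbits of $v_1$ and $v_M$.

\begin{lemma}\label{limit}
The cone $K_\Theta$ is contained in the cone spanned by $\Theta$. We have $\xi(z,z)\in K_{\Delta^*}$, and $\xi(z,z)\in K_\Delta$ if $w$ does not halt.
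\end{lemma}

\begin{proof}
The functionals $\langle v_1,\cdot\rangle$ and $\langle v_M,\cdot\rangle$ are nonnegative on $\Theta$. By Lemma~\ref{pingpong}, when a reduced word in the reflections is applied to $v_1$ or $v_M$, each reflection adds a nonnegative multiple of an element of $\Theta$. This proves the first assertion. In particular, the functional $1$ is positive on $K_\Theta\setminus\{0\}$.

Let $\Theta=\Delta^*$, or let $\Theta=\Delta$ and assume that $w$ does not halt. Let $g$ run through the prefixes of $\omega$ that end with a letter $\mathsf t^{\pm1}$ read in state $0$. Then $g'=u\out(g)$ is also a prefix of $\omega$, and $\theta=(g,g'u^{-1})$ lies in $G_\Theta$ by Lemmas~\ref{skeleton} and~\ref{roots}.

The reduced form of $g$ ends in $\mathsf t^{\pm1}$, so $gJ_1\subseteq I(g)$. The reduced form of $g'$ ends in $\mathsf e^{\mp1}\mathsf d^{-1}\mathsf c^{-j}$, where $\gamma_j=\mathsf t$ and hence $j>1$. Therefore $g'u^{-1}J_1'=I(g'\mathsf{cd})$. Both intervals shrink to $z$ as $g$ grows. By (b), the vectors $\theta v_1\in K_\Theta$, divided by their positive values under the functional $1$, converge to $\xi(z,z)$.
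\end{proof}

We can now combine the two sections. Let $\Lambda\cong{\mathbb Z}^4$ be the group of integer combinations of $1,x,y,xy$.

\begin{theorem}\label{dichotomy}
There are an iterated projective bundle $X$ over $k$ and a rational point $o\in X$, independent of $w$, and a homomorphism $\lambda\mapsto L_\lambda$ from $\Lambda$ to $\Pic X$, computable from $w$, with the following properties.
\begin{enumerate}
\item[$(1)$] If $w$ does not halt, then $L_\lambda$ has no nonzero section for $\lambda\ne0$.
\item[$(2)$] If $w$ halts, then some $L_\lambda$ isolates $o$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $X$ be the product of the varieties given by Proposition~\ref{variety} for the graph on $\Delta$ and for the triangle, and let $o$ be the pair of marked points. Put
$$d(\lambda)=(\lambda(\alpha))_{\alpha\in\Delta},\qquad Q_\lambda(x)=-2\lambda(x,x),\qquad L_\lambda=L(d(\lambda))\boxtimes L(\delta(Q_\lambda)).$$

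Suppose $w$ does not halt and $L_\lambda$ has a nonzero section. By Proposition~\ref{variety} and Lemma~\ref{triangle}, $Q_\lambda\geq0$ and $\lambda\circ\theta\geq0$ on $\Delta$ for some $\theta\in G_\Delta$. By Lemma~\ref{limit}, $\lambda\geq0$ on $\theta K_\Delta=K_\Delta$, so $\lambda(z,z)\geq0$. Thus $z$ is a double root of $Q_\lambda$. Since $z$ is irrational, $Q_\lambda=0$, and $\lambda$ is a multiple of $x-y$. The intervals $J_j'$ lie in $I(u)$, which is strictly between $J_1$ and $J_M$. Hence $x-y$ is negative on $v_1$ and positive on $v_M$. Both vectors are in $K_\Delta$, so $\lambda=0$.

Suppose $w$ halts. Write $\omega=g\omega'$, where $\omega'$ begins with the first letter $\mathsf h^{\pm1}$ that is read in state $0$, and let $\gamma_j=\mathsf h$. Then $\theta=(g,u\varphi(g)u^{-1})$ lies in $G_\Delta$. The vector $\theta^{-1}\xi(z,z)$ is a multiple of $\xi(x_0,y_0)$, where $x_0$ and $y_0$ are the values of the reductions of $\omega'$ and $u\out(\omega')$. The multiple is positive, because the vector lies in $K_{\Delta^*}$. These two reductions begin with $\mathsf h^{\pm1}$ and $u\mathsf c^j\mathsf d$, so $(x_0,y_0)\in J_j\times J_j'$. By (a), the functional
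$$\lambda_0=\langle\xi(z,z),\cdot\rangle=-(x-z)(y-z)$$
is positive on $\theta\Delta$.

It follows that $d(\lambda)$ is eventually positive for all real $\lambda$ near $\lambda_0$. The linear map $\lambda\mapsto Q_\lambda$ is surjective, hence open, and $Q_{\lambda_0}=2(x-z)^2\geq0$. By Lemma~\ref{triangle}, the open cone on which $d(\lambda)$ and $\delta(Q_\lambda)$ are both eventually positive is nonempty. It therefore contains some $\lambda\in\Lambda$. Both factors of $L_\lambda$ isolate their marked points by Proposition~\ref{variety}, so $L_\lambda$ isolates $o$.
\end{proof}

\section{Closed connected sets that encode a computation}

It remains to build a curve $Y$ and a copy of $X$ meeting it, in such a way that every divisor disjoint from $Y$ restricts on $X$ to one of the classes $L_\lambda$. The following lemma is applied twice.

\begin{lemma}\label{bundle}
Let $P$ be a normal rational closed subvariety of ${\mathbb P}^r\times{\mathbb A}^s$, and let $E$ be a nonempty complete proper closed subset of $P$. For each integer $N\geq(\dim P+1)^2$, there is a Zariski locally trivial ${\mathbb A}^N$-bundle $P'\to P$ with a section over $E$, whose image we identify with $E$, such that the following hold.
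\begin{enumerate}
\item[$(1)$] The ring $B=\Gamma(P',{\mathcal O})$ is finitely generated, and $P'\to\Spec B$ is projective and birational. The connected components of $E$ are fibers of this morphism, and its other fibers are points.
\item[$(2)$] The function field of $P'$ is generated by algebraically independent elements of $B$ that vanish on $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $m=\dim P+1$. By homogeneous prime avoidance, some positive power ${\mathcal M}$ of ${\mathcal O}(1)$ has sections $a_1,\ldots,a_m$ whose set of common zeros is $E$, and nonzero sections $b_1,\ldots,b_m$ with no common zero. Let $e=N-m(m-1)\geq1$. Consider the total space of $({\mathcal M}^{-1})^{\oplus(m^2+e)}$, with fiber coordinates $t_{ij}$ and $t_1,\ldots,t_e$. Define $P'$ by the equations
$$a_i=\sum_{j=1}^m b_j^2t_{ij}\qquad(1\leq i\leq m).$$
Where $b_j\ne0$ we can solve for the $t_{ij}$, so $P'$ is a locally trivial ${\mathbb A}^N$-bundle. It meets the zero section exactly over $E$.

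The product of a fiber coordinate with a monomial section of ${\mathcal M}$ is a regular function. These functions, together with the coordinates of ${\mathbb A}^s$, define a morphism $\psi$ from $P'$ to an affine space ${\mathbb A}$. The induced map $P'\to{\mathbb P}^r\times{\mathbb A}$ is a closed embedding, so $\psi$ is projective. Moreover, $\psi$ is an embedding off $E$, the set $\psi(E)$ is finite, and $\psi^{-1}\psi(E)=E$. Stein factorization gives (1).

The same argument applies to the rational variety $P''$ obtained by omitting $t_e$. Hence its function field is $k(c_1/c_0,\ldots,c_l/c_0)$, where $l=\dim P''$ and the $c_i$ are regular on $P''$. The $l+1$ functions $c_ib_1t_e$ satisfy (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $X$, $o$ and $L_\lambda$ be as in Theorem~\ref{dichotomy}. A numerically trivial line bundle on an iterated projective bundle is trivial. We may therefore fix a connected curve $C\subset X$ through $o$ such that every line bundle that is trivial on $C$ is trivial on $X$. It suffices to take curves whose classes span the numerical classes of curves, and to join them to $o$ by further curves. Since $C$ has a rational point, it is geometrically connected.

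\smallskip
{\it Step 1: two copies of $X$.} Let $L_1,\ldots,L_4$ be the bundles attached to a basis of $\Lambda$. Let $\rho:P\to X$ be the fiber product of the four ${\mathbb P}^1$-bundles that compactify the $L_a$. Denote their zero and infinity divisors by $\Sigma_a^0$ and $\Sigma_a^\infty$, so that ${\mathcal O}(\Sigma_a^0-\Sigma_a^\infty)\cong\rho^*L_a$. Put
$$X_0=\bigcap_a\Sigma_a^0,\qquad X_1=\bigcap_a\Sigma_a^\infty.$$
These are disjoint copies of $X$, with marked points $o_0$ and $o_1$. We regard $C$ as a curve in $X_1$.

Every line bundle on $P$ has the form $\rho^*L\otimes{\mathcal O}(\sum\lambda_a\Sigma_a^0)$. It restricts to $L$ on $X_1$ and to $L\otimes L_\lambda$ on $X_0$. Therefore:
\begin{equation}\label{restriction}
\text{a line bundle on $P$ that is trivial on $C$ restricts on $X_0$ to some $L_\lambda$.}
\end{equation}
Let $U\to P$ be the bundle given by Lemma~\ref{bundle} for the subset $X_0\cup X_1$.

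\smallskip
{\it Step 2: the set $Z$.} Let $\iota$ interchange the factors of $U\times U$. The quotient $\Sym^2U$ is normal and is projective over an affine variety. It is also rational. Indeed, let $y_j$ and $y_j'$ be birational coordinates on the two factors, and define $p_j,q_j$ for $j>1$ by $y_j=p_j+q_jy_1$ and $y_j'=p_j+q_jy_1'$. Then the fixed field is generated by $y_1+y_1'$, $y_1y_1'$ and the $p_j,q_j$.

In $U\times U$, consider
$$Y'=\{o_0\}\times C,\qquad E'=Y'\cup(X_0\times\{o_1\}).$$
The set $E'$ is connected and disjoint from $\iota E'$. Thus the quotient map is \'etale along $E'$ and carries $Y'\subset E'$ isomorphically onto subsets $Y\subset E$ of $\Sym^2U$.

Let $W\to\Sym^2U$ be the bundle given by Lemma~\ref{bundle} for $E$. It is nonsingular along $E$. Let $R_0$ be the local ring of $\Spec\Gamma(W,{\mathcal O})$ at the image of $E$. Since $\dim X$ is independent of $w$, we can arrange that $\dim W=n$ for any prescribed $n$ above a bound $n_0$ independent of $w$ and $k$. The generators in Lemma~\ref{bundle}(2) then identify $k(W)$ with $F=k(x_1,\ldots,x_n)$ in such a way that $R_0$ dominates $D$.

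Let $Z$ be the set of valuation rings centered on $Y$. By Lemma~\ref{geometric}, it is a closed connected constructible subset of $\Val(D)$. All the choices above can be made over the prime field by exhaustive search, and the required properties can be checked by elimination. Hence a description of $Z$ is computable from $w$.

\smallskip
{\it Step 3: if $w$ does not halt, then $Z$ is not a fiber.} Let $W'$ be the pullback of $W$ to $U\times U$. It is a tower of affine space bundles over $P\times P$, and it contains $E'$ and $\iota E'$. Since $P$ is an iterated projective bundle, $W'$ is nonsingular and every line bundle on $W'$ is the pullback of some ${\mathcal L}\boxtimes{\mathcal L}'$ with ${\mathcal L},{\mathcal L}'\in\Pic P$.

Let $f\in F$ be regular along $Y$. Its divisor of poles $\Pi$ on $W'$ is disjoint from $\{o_0\}\times C$ and from $C\times\{o_0\}$. Write ${\mathcal O}(\Pi)={\mathcal L}\boxtimes{\mathcal L}'$. Then ${\mathcal L}$ is trivial on $C$, so ${\mathcal L}|_{X_0}=L_\lambda$ for some $\lambda$ by \eqref{restriction}. The equation of $\Pi$ restricts on $X_0\times\{o_1\}$ to a section of $L_\lambda$ that does not vanish at $(o_0,o_1)$. By Theorem~\ref{dichotomy}(1), $\lambda=0$, so this section vanishes nowhere. Thus $\Pi$ is disjoint from $E'$, and $f$ is regular along $E$. By Lemma~\ref{geometric}(1), $A(Z)=R_0$ and $Z$ is not a fiber.

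\smallskip
{\it Step 4: if $w$ halts, then $Z$ is a fiber.} By Theorem~\ref{dichotomy}(2), there are $\lambda\in\Lambda$ and sections $s_0,\ldots,s_r$ of $L_\lambda$ that isolate $o$. Pull the divisors $\Sigma_a^0$ and $\Sigma_a^\infty$ back to $U$, and let ${\mathcal L}={\mathcal O}_U(\sum\lambda_a\Sigma_a^0)$. Away from the $\Sigma_a^\infty$ this bundle is the pullback of $L_\lambda$, and away from the $\Sigma_a^0$ it is trivial.

The sets $X_0$ and $X_1$ are fibers of the projective morphism $U\to\Spec\Gamma(U,{\mathcal O})$. Hence there is a regular function $\epsilon_0$ on $U$ that equals $1$ on $X_0$ and vanishes on all the $\Sigma_a^\infty$. Likewise there is $\epsilon_1$ that equals $1$ on $X_1$ and vanishes on all the $\Sigma_a^0$. Multiplying the pullbacks of the $s_i$ by a high power of $\epsilon_0$, we obtain global sections $\tilde s_i$ of ${\mathcal L}$ that restrict to $s_i$ on $X_0$ and to $0$ on $X_1$. Similarly, a high power of $\epsilon_1$ gives a global section $\tau$ that restricts to $0$ on $X_0$ and to $1$ on $X_1$.

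The sections
$$\eta_i=\tilde s_i\boxtimes\tau+\tau\boxtimes\tilde s_i$$
of ${\mathcal L}\boxtimes{\mathcal L}$ are symmetric, and they restrict to $s_i\boxtimes1$ on $X_0\times X_1$. Thus the functions $f_i=\eta_i/\eta_0$, for $1\leq i\leq r$, lie in $F$. They are regular along $Y$ and vanish on $Y$. Near $(o_0,o_1)$ they restrict on $X_0\times\{o_1\}$ to the functions $s_i/s_0$. Therefore $Y$ is their set of common zeros in a neighborhood of $Y$ in $E$. By Lemma~\ref{geometric}(2), $Z$ is a fiber and $A(Z)$ is essentially of finite type over $k$.

\smallskip
We have shown that $Z$ is a fiber if and only if $w$ halts, and that $A(Z)$ is essentially of finite type in either case. The theorem follows from Lemma~\ref{tag}.
\end{proof}

The obstruction in the theorem cannot be detected in an \'etale neighborhood of the curve, as the next example shows.

\begin{example}
With the notation of the proof, $W'\to W$ is \'etale along $Y'$ and maps $Y'$ isomorphically onto $Y$. The set $E'$ is a fiber of $W'\to\Spec\Gamma(W',{\mathcal O})$. The first projection gives a morphism $W'\to X$, and the pullbacks of local equations for $o$ cut out $Y'$ in a neighborhood of $Y'$ in $E'$. By the argument of Lemma~\ref{geometric}(2), the valuation rings of $k(W')$ centered on $Y'$ are exactly those that dominate a normal local ring. This holds whether or not $w$ halts. Thus each of our curves becomes a fiber on a double cover that is \'etale along it, and the undecidable question is whether the contraction descends to $F$.
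\end{example}

Call a complete connected curve in a variety {\it algebraically contractible} if it is, as a set, a fiber of a morphism from one of its Zariski neighborhoods to an affine variety.

\begin{corollary}
Let $k$ be a field and $n\geq n_0$. No algorithm decides whether a complete connected curve in a nonsingular rational variety of dimension $n$, both given by equations over the prime field, is algebraically contractible.
\end{corollary}

\begin{proof}
Consider $Y$ in the nonsingular locus of $W$. If $w$ halts, then the functions $f_i$ of Step~4, together with generators of ${\mathfrak m}_{R_0}$, cut out $Y$ in a Zariski neighborhood. If $w$ does not halt, then by Step~3 every function regular along $Y$ is constant on $E$. Every neighborhood of $Y$ contains points of $E\setminus Y$, so $Y$ is not algebraically contractible.
\end{proof}

\end{document}
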